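\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\Mass}{\mathbb M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Erel}{\mathcal E_{\mathrm{rel}}}
\newcommand{\bub}{\mathfrak e}
\newcommand{\pr}{\mathrm{pr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\title{The weak density problem for Sobolev maps\\ into compact manifolds is Diophantine}
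\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sequential weak density of smooth maps in $W^{1,p}(Q^m;\Nc)$, where $2\le p<m$ is an integer, $Q^m$ is a cube, and $\Nc$ is a closed manifold. Strong density depends only on the group $\pi_p(\Nc)$. We show that weak density depends on arithmetic. To every integer polynomial $P$ we attach a target with free abelian fundamental group for which weak density holds if and only if $P$ has a rational zero, and a target with fundamental group $F_2\times\Z^{2p+1}$ for which it holds if and only if $P$ has an integer zero. Hence no algorithm decides the weak density problem, even for the Dirichlet energy in dimension three and a fixed fundamental group. The proofs rest on a necessary and sufficient condition for weak density which, for $p=2$, covers every target with virtually abelian fundamental group.
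\end{abstract}

\section{Introduction}

This paper concerns the weak approximation of manifold-valued Sobolev maps by smooth maps. Let $\Nc$ be a smooth closed connected Riemannian manifold, isometrically embedded in $\R^\nu$, and let $Q^m=(-1,1)^m$. The space $W^{1,p}(Q^m;\Nc)$ consists of the maps in $W^{1,p}(Q^m;\R^\nu)$ with almost all their values in $\Nc$. We say that smooth maps are \emph{weakly dense} in this space if each of its elements is the $L^p$ limit of a sequence in $C^\infty(\overline Q{}^m;\Nc)$ which is bounded in $W^{1,p}$.

For strong convergence, the corresponding question is closed. When $p<m$, Bethuel \cite{Be91} proved that smooth maps are strongly dense exactly when $\pi_{[p]}(\Nc)=\{0\}$. After the work of Brezis and Mironescu \cite{BM} and of Bousquet, Ponce, and Van Schaftingen \cite{BPVS}, Detaille \cite{D} extended this criterion to all the spaces $W^{s,p}$.

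If $p$ is not an integer, weak and strong density are equivalent \cite{Be91}. If $p$ is an integer, they are not, because a topological singularity can then be removed at a finite cost in energy. Weak density holds in $W^{1,2}(Q^3;\Sp^2)$ \cite{Be90,BBC}, for all $(p-1)$-connected targets \cite{Haj}, and for further targets when $p=2$ \cite{PR}. It was conjectured that, on a cube, it holds for every target \cite[Conjecture~7.1]{HL2}. Bethuel \cite{Be20} disproved this in $W^{1,3}(Q^4;\Sp^2)$, and Detaille and Van Schaftingen \cite{DVS} found counterexamples for every integer $p\ge2$.

It remains to determine for which targets weak density holds. In view of the strong density theorem, one would hope for a test on a few computable invariants of $\Nc$. Our main result shows that the answer has an entirely different nature.

\begin{thm}\label{thm:Q}
Let $p\ge2$ be an integer and let $P\in\Z[y_1,\dots,y_r]$. There exists a closed manifold $\Nc_P$ of dimension $2p+2$, with
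\[
\pi_1(\Nc_P)\simeq\Z^{(p+1)(r+2)}\qquad\text{and}\qquad\pi_j(\Nc_P)=\{0\}\quad\text{for }1<j<p,
\]
such that, for every $m>p$, smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc_P)$ if and only if $P$ has a zero in $\Q^r$.
\end{thm}

For instance, take $p=2$ and $P=y_2^2(y_1^3-k^2y_1)-1$, with $k$ a positive integer. We obtain a closed $6$-manifold with fundamental group $\Z^{12}$ for which weak density holds in $W^{1,2}(Q^3;\Nc_P)$ if and only if $k$ is a congruent number.

Allowing a factor $F_2$, the free group of rank two, we can detect integer zeros with a fundamental group that does not depend on $P$.

\begin{thm}\label{thm:Z}
Let $p\ge2$ be an integer and let $P\in\Z[y_1,\dots,y_r]$. There exists a closed manifold $\Nc'_P$ of dimension $2p+2$, with
\[
\pi_1(\Nc'_P)\simeq F_2\times\Z^{2p+1}\qquad\text{and}\qquad\pi_j(\Nc'_P)=\{0\}\quad\text{for }1<j<p,
\]
such that, for every $m>p$, smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc'_P)$ if and only if $P$ has a zero in $\Z^r$.
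\end{thm}

Triangulations of $\Nc_P$ and $\Nc_P'$ can be computed from $P$. The negative solution of Hilbert's tenth problem therefore transfers to the weak density problem.

\begin{cor}\label{cor:undecidable}
Fix integers $m>p\ge2$. No algorithm decides, given a triangulated smooth closed manifold $\Nc$ with $\pi_1(\Nc)\simeq F_2\times\Z^{2p+1}$, whether smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc)$.
\end{cor}

Two recent preprints \cite{OAI,BB} give a negative solution to Hilbert's tenth problem over $\Q$. Combined with \cite{BB}, Theorem~\ref{thm:Q} yields the same conclusion with $\pi_1(\Nc)\simeq\Z^d$, for a fixed $d$ depending on $p$; see Section~\ref{sect:undecidability}. None of our numbered statements depends on these preprints. The abelian case shows that the phenomenon is unrelated to the word problem for groups. Indeed, when $\pi_1(\Nc)\simeq\Z^d$, a presentation of the module $\pi_2(\Nc)$ is computable, and \emph{strong} density in $W^{1,2}$ is decidable.

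Theorems~\ref{thm:Q} and~\ref{thm:Z} are equivalences, and to prove them we need an exact criterion for weak density. We state it here in its simplest form. Assume that the universal covering $\tN$ is $(p-1)$-connected, which is no restriction when $p=2$, and that $\pi_1(\Nc)$ contains $\Z^d$ as a subgroup of finite index. There is then a $\Z^d$-equivariant Lipschitz map $\tilde s$ from the $p$-skeleton of the unit grid of $\R^d$ to $\tN$. For a $(p+1)$-face $\tau$ of the grid, let $\kappa(\partial\tau)\in\pi_p(\tN)$ be the class of $\tilde s_{\vert\partial\tau}$. This cocycle represents the first Postnikov invariant of $\tN/\Z^d$. Define also the \emph{bubbling energy} of $\gamma\in\pi_p(\tN)$ by
\begin{equation}\label{eq:bubbling}
\bub(\gamma)=\inf\Bigl\{\int_{\Sp^p}|Df|^p : f\colon\Sp^p\to\tN\text{ is Lipschitz and represents }\gamma\Bigr\}.
\end{equation}

\begin{thm}\label{thm:criterion}
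Under these assumptions, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc)$ for every $m>p$;
\item they are weakly dense for one value of $m\ge\max(d,p+1)$;
\item there exists $A>0$ such that, for every integer $L\ge1$, there is a $\pi_p(\tN)$-valued cochain $c$ on the $p$-faces $\sigma$ of $[0,L]^d$ with $c(\partial\tau)=\kappa(\partial\tau)$ for every $(p+1)$-face $\tau$, and $\sum_\sigma\bub(c(\sigma))\le AL^d$.
\end{enumerate}
\end{thm}

Several ingredients come from earlier work. Removing singularities along a connection, whose size is controlled by counting preimages, goes back to \cite{ABL,Be90,BBC,PR}. The logarithmic divergence of branched transport at the critical exponent is the obstruction found in \cite{Be20}, and its realization by the skeleton of a torus is due to \cite{DVS}. The splitting of a homotopy class into a bounded part and a filling volume is used by Manin \cite{Man} in his study of volume distortion, and condition (c) is an averaged relative of his vanishing condition in $L_\infty$ cohomology. Diophantine equations have been encoded before in homotopy theory \cite{An} and in modules over Laurent polynomials \cite{Dong}. What is new here is that they control whether the obstruction of \cite{Be20,DVS} survives.

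Canevari and Orlandi \cite{CO} recently characterized the individual maps that are weak limits of smooth maps, when $m=p+1$ and $\pi_1(\Nc)$ acts trivially on $\pi_p(\Nc)$. In our examples this action carries all the information. In particular, we do not settle the problem for simply connected targets. We also restrict ourselves to first order spaces.

Section~\ref{sect:sketch} fixes the notation and outlines the argument. In Section~\ref{sect:connecting} we prove a general form of Theorem~\ref{thm:criterion}. In Section~\ref{sect:realization} we build targets from algebraic data. Theorems~\ref{thm:Q} and~\ref{thm:Z} are proved in Sections~\ref{sect:rational} and~\ref{sect:integer}, and Corollary~\ref{cor:undecidable} in Section~\ref{sect:undecidability}.

\section{Definitions and sketch of the proof}\label{sect:sketch}

Throughout, $p\ge2$ is an integer and $n=p+1$. The \emph{relaxed energy} of $u\in W^{1,p}(Q^m;\Nc)$ is
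\[
\Erel(u)=\inf\Bigl\{\liminf_{k\to\infty}\int_{Q^m}|Du_k|^p : u_k\in C^\infty(\overline Q{}^m;\Nc),\ u_k\to u\text{ in }L^p\Bigr\}.
\]
It is lower semicontinuous for the $L^p$ convergence, and weak density means that it is always finite. By mollification and projection, Lipschitz maps may replace smooth maps in this definition. In particular, cubes and balls are equivalent for our purposes. We use two known facts, valid for $m>p$.
\begin{itemize}
\item[(R)] The maps that are smooth outside a finite union of planes of dimension $m-p-1$ are strongly dense in $W^{1,p}(Q^m;\Nc)$; see \cite{Be91} and \cite[Theorem~1.2]{D}.
\item[(U)] If smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc)$, then there exists $C>0$ such that $\Erel(u)\le C\int_{Q^m}|Du|^p$ for every $u$; see \cite[Theorem~9.6]{HL3} and \cite[Theorem~1.2]{MVS}.
\end{itemize}

A \emph{cubication} $K$ is a closed box divided into equal cubes, and $K^j$ is the union of its $j$-faces. If $K$ has dimension $m$, the \emph{homogeneous retraction} $h$ onto $K^p$ is obtained by projecting each $j$-face radially from its center onto its boundary, for $j=m,\dots,p+1$. It is defined outside a set of dimension $m-p-1$, maps each cube into itself, belongs to $W^{1,p}$, and is Lipschitz away from its singular set. We use freely that a Lipschitz map from a subcomplex of $K$ to $\Nc$ has a Lipschitz extension to $K$ as soon as it has a continuous one.

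We give $\R^d$ the cell structure of the unit grid. We fix a smooth triangulation of $\Nc$ and lift it to $\tN$. Cellular chains are finite, with integer coefficients. We write $C_j$ and $Z_j$ for the groups of $j$-chains and $j$-cycles, and $|z|$ for the sum of the absolute values of the coefficients of $z$.

\emph{From now on, $\tN$ is $(p-1)$-connected.} By the Hurewicz theorem, we may identify
\[
\pi=\pi_p(\tN)=H_p(\tN).
\]
The deck group $G=\pi_1(\Nc)$ acts on $\pi$ and preserves the bubbling energy~\eqref{eq:bubbling}.

Let us outline the proof of Theorem~\ref{thm:Q} when $p=2$. Our targets admit a periodic map $u_0\colon\R^3\to\Nc$ with one singularity in each unit cube. All these singularities have the same class $e\in\pi$, which is invariant under $G$. We show in Section~\ref{sect:connecting} that this single map decides the problem: weak density holds if and only if the charges $e$ can be evacuated to infinity at a bounded cost per unit volume.

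There are two ways to carry a charge $ke$. The first is to use one large bubble, of energy about $k^{2/3}$. This exponent is critical, and transport by such bubbles costs a fixed amount at each dyadic scale, which is too much in total. The second is to write $ke$ as a short sum of translates of generators of the $G$-module $\pi$, and to use one small bubble for each term. The translations are free of charge, since thin necks have almost no energy. In Section~\ref{sect:realization} we show that a relation $qe=\sum_{i=1}^3(h_i-1)w_i$, with $q\ne0$ and commuting $h_i\in G$, gives weak density. We also show that weak density fails if $ke$ always requires many more than $k^{2/3}$ terms.

It remains to design the module. Its elements are integral $2$-chains in some $\R^D$ with coefficients in a lattice, and a cycle is identified with $e$ times a signed volume that it encloses. The action of $\Z^D$ on the coefficients is unipotent. As a result, a large piece of surface is cheap only if its tangent plane and its coefficient satisfy a bilinear equation, and we choose this equation so that it forces $P=0$. A rational zero gives the required relation. Conversely, large cycles with optimal volume converge after rescaling to a nonzero current. By the closure theorem of Federer and Fleming, this current still has \emph{integer} multiplicities, and they provide a rational zero.

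Two classical constructions relate $\bub$ to chains. We include their short proofs.

\begin{lemma}\label{lem:bubble}
Let $\Sigma$ be an oriented $p$-dimensional cube or sphere, let $f\colon\Sigma\to\tN$ be Lipschitz, and let $B\subset\Sigma$ be an open ball. For $\gamma\in\pi$ and $\varepsilon>0$, there is a Lipschitz map $f'$, equal to $f$ outside $B$, such that the singular cycle $f'_\#\Sigma-f_\#\Sigma$ has class $\gamma$ and
\[
\int_\Sigma|Df'|^p\le\int_\Sigma|Df|^p+\bub(\gamma)+\varepsilon .
\]
\end{lemma}

\begin{proof}
Collapsing a small ball $B_\rho\subset B$ to its center, we make $f$ equal to a constant $y$ on $B_\rho$, at a cost $O(\rho^p)$. In the same way, an almost optimal representative of $\gamma$ may be taken equal to a constant $y'$ near a pole. By conformal invariance, we transplant it into an arbitrarily small ball $B_\delta$, with boundary value $y'$. On $B_\rho\setminus B_\delta$ we follow a fixed Lipschitz path from $y'$ to $y$, with parameter $\log(|x|/\delta)/\log(\rho/\delta)$. This costs $O(\log(\rho/\delta)^{1-p})$, which tends to $0$ with $\delta$.
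\end{proof}

In particular, $\bub$ is subadditive. Clearly, $\bub(-\gamma)=\bub(\gamma)$.

\begin{lemma}\label{lem:FF}
Let $\Sigma$ be the $p$-skeleton of a cubication, or the sphere $\Sp^p$ with one $p$-cell. Every Lipschitz map $f\colon\Sigma\to\tN$ is homotopic to a cellular map $g$ such that
\[
\sum_\sigma|g_\#\sigma|\le C\int_\Sigma|Df|^p,
\]
where $\sigma$ runs over the $p$-cells of $\Sigma$ and $C$ depends only on $p$ and on the triangulated manifold $\Nc$.
\end{lemma}

\begin{proof}
We follow \cite{FF}. The simplices of $\tN$ are uniformly bi-Lipschitz to standard ones, and the $p$-volume of $f$ is at most $\int_\Sigma|Df|^p$. For $j=\dim\Nc,\dots,p+1$, we project each $j$-simplex radially onto its boundary, from a point $y$ of its central part that is not in the image. This multiplies the volume element by at most $C|f-y|^{-p}$, whose average in $y$ is bounded since $p<j$. We may thus assume that $f$ takes its values in the $p$-skeleton.

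By the area formula, each $p$-simplex $\tau$ has an interior point $y_\tau$, outside the image of the $(p-1)$-skeleton of $\Sigma$, whose preimages are nondegenerate points of differentiability and are at most $C\operatorname{vol}(f_{\vert f^{-1}(\tau)})$ in number. Expand a small neighborhood of $y_\tau$ onto $\tau$. The $(p-1)$-skeleton of $\Sigma$ is then mapped into that of $\tN$, and a homotopy within the latter makes the map cellular. The coefficient of $\tau$ in $g_\#\sigma$ is the signed number of preimages of $y_\tau$ in $\sigma$.
\end{proof}

\section{Connecting}\label{sect:connecting}

In this section we reduce weak density to a problem about cochains on a grid. The following structure is common to the targets of Theorems~\ref{thm:Q}, \ref{thm:Z}, and~\ref{thm:criterion}.

\begin{definition}\label{def:model}
A \emph{periodic model of dimension $d$} for $\Nc$ consists of:
\begin{enumerate}[label=(\roman*)]
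\item a Lipschitz map $\tilde s$ from the $p$-skeleton of $\R^d$ to $\tN$, whose projection $s$ to $\Nc$ is $\Z^d$-periodic; we denote by $\kappa\colon Z_p(\R^d)\to\pi$ the map that it induces in homology;
\item a subgroup $G'\subset G$ of finite index, a surjective homomorphism $\chi\colon G'\to\Z^d$, and a $\chi$-equivariant homomorphism $\phi\colon C_p(\tN)\to C_p(\R^d)$ that sends cycles to cycles;
\item a $G'$-equivariant homomorphism $\rho\colon C_p(\tN)\to\pi$ such that
\begin{equation}\label{eq:splitting}
[z]=\rho(z)+\kappa(\phi z)\qquad\text{for every }z\in Z_p(\tN).
\end{equation}
\end{enumerate}
\end{definition}

Since $G'$ has finitely many orbits of simplices, we have
\begin{equation}\label{eq:bounded}
|\phi z|+\bub(\rho(z))\le C|z|\qquad\text{for every }z\in C_p(\tN).
\end{equation}
A \emph{connection} on $[0,L]^d$ is a homomorphism $c\colon C_p([0,L]^d)\to\pi$ that agrees with $\kappa$ on cycles, or equivalently on the boundaries of the $(p+1)$-faces. We set
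\[
\Lambda(L)=\inf\Bigl\{\sum_{\sigma\subset[0,L]^d}\bub(c(\sigma)) : c\text{ is a connection on }[0,L]^d\Bigr\}.
\]

\begin{prop}\label{prop:connecting}
Assume that $\Nc$ has a periodic model of dimension $d$.
\begin{enumerate}[label=(\roman*)]
\item If $\Lambda(L)=O(L^d)$, then smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc)$ for every $m>p$.
\item If smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc)$ for some $m\ge\max(d,p+1)$, then $\Lambda(L)=O(L^d)$.
\end{enumerate}
\end{prop}

For (i), we remove the topological obstruction on a fine skeleton by inserting bubbles, and then fill the cubes. The filling is done by the next lemma, whose idea is due to White \cite{Wh}.

\begin{lemma}\label{lem:filling}
Let $K$ be an $m$-dimensional cubication with edge length $\eta$, let $F\colon K\to\Nc$ be Lipschitz, and let $\varepsilon>0$. There is a Lipschitz map $F'\colon K\to\Nc$, equal to $F\circ h$ outside a set of measure at most $\varepsilon$, such that
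\[
\int_K|DF'|^p\le C\eta^{m-p}\int_{K^p}|DF|^p+\varepsilon,
\]
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Set $F_p=F$. Let $j>p$, and assume that a Lipschitz map $F_{j-1}\colon K\to\Nc$ has been defined. Identify each $j$-face with $[-1,1]^j$, and set
\[
F_j(x)=F_{j-1}\bigl(x/\max(|x|_\infty,\delta_j)\bigr)
\]
on this face, for a small $\delta_j>0$. On $K^j$, the map $F_j$ is homotopic to $F_{j-1}$, so it has a Lipschitz extension to $K$. Since $j>p$, radial integration gives
\[
\int_{K^j}|DF_j|^p\le C\eta\int_{K^{j-1}}|DF_{j-1}|^p+\delta_j^{\,j-p}\int_{K^j}|DF_{j-1}|^p .
\]
We choose $\delta_{p+1},\dots,\delta_m$ successively small enough, and take $F'=F_m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connecting}\,(i)]
Let $u\colon Q^m\to\Nc$ be a $W^{1,p}$ map as in (R), with singular set $T$, and let $Q'\Subset Q^m$ be a concentric cube. We approximate $u$ in $L^p(Q')$ by Lipschitz maps with energy at most $C\int_{Q^m}|Du|^p+o(1)$, where $C$ does not depend on $u$ or $Q'$. By dilation, (R), and lower semicontinuity, this proves that $\Erel(u)\le C\int_{Q^m}|Du|^p$ for every $u\in W^{1,p}(Q^m;\Nc)$.

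\emph{Step 1: Choice of a skeleton.} Let $\eta>0$ be small. Averaging over the translates of a grid, we find a cubication $K$ of edge length $\eta$, with $Q'\subset K\subset Q^m$ and $K^p\cap T=\varnothing$, such that
\begin{equation}\label{eq:skeleton}
\eta^{m-p}\int_{K^p}|Du|^p\le C\int_{Q^m}|Du|^p .
\end{equation}
As $K^p$ is simply connected, $u_{\vert K^p}$ has a Lipschitz lifting $f\colon K^p\to\tN$. Let $g$ be given by Lemma~\ref{lem:FF}, and set $z_\sigma=\phi(g_\#\sigma)$ for each $p$-face $\sigma$ of $K$.

\emph{Step 2: Pulling back a connection.} By assumption, there is a constant $A$ such that every $[0,L]^d$ has a connection $c$ with $\sum\bub(c(\cdot))\le AL^d$. Let $Y$ be the set of those $y\in\Z^d$ for which all the translated chains $z_\sigma+y$ are supported in $[0,L]^d$. We fix $L$ so large that $Y$ has at least $L^d/2$ elements. By subadditivity,
\[
\frac1{\operatorname{card}Y}\sum_{y\in Y}\sum_\sigma\bub(c(z_\sigma+y))\le2A\sum_\sigma|z_\sigma| .
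\]
Pick $y\in Y$ for which the inner sum does not exceed its average. Replacing $f$ and $g$ by their images under an element of $\chi^{-1}(y)$, we may assume that $y=0$. Define the cochain
\[
b(\sigma)=\rho(g_\#\sigma)+c(\phi\,g_\#\sigma).
\]
By \eqref{eq:bounded} and Lemma~\ref{lem:FF}, we have $\sum_\sigma\bub(b(\sigma))\le C\int_{K^p}|Du|^p$. By \eqref{eq:splitting}, we have $b(z)=f_*[z]$ for every $p$-cycle $z$ of $K$.

\emph{Step 3: Removing the singularities.} Using Lemma~\ref{lem:bubble}, insert in each face $\sigma$ a bubble of class $-b(\sigma)$. We obtain a Lipschitz map $f'\colon K^p\to\tN$ with
\[
\int_{K^p}|Df'|^p\le C\int_{K^p}|Du|^p+\eta,
\]
which induces zero on $H_p(K^p)$. We take the bubbles so small that $f'\circ h=f\circ h$ outside a set of measure at most $\eta$. By the Hurewicz theorem, $f'$ extends to $K^{p+1}$. Since the inclusion of $K^p$ in $K^{p+1}$ is null-homotopic, so is $f'$. Its projection to $\Nc$ therefore has a Lipschitz extension $F$ to $K$.

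Let $u_\eta=F'$ be given by Lemma~\ref{lem:filling} with $\varepsilon=\eta$. By \eqref{eq:skeleton}, the energy of $u_\eta$ satisfies the required bound. Moreover, $u_\eta=u\circ h$ outside a set of measure at most $2\eta$, and $|h(x)-x|\le\sqrt m\,\eta$. Since $u$ is continuous outside $T$ and $\Nc$ is bounded, $u_\eta\to u$ in $L^p(Q')$ as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connecting}\,(ii)]
If $d\le p$, then $Z_p(\R^d)=0$ and $\Lambda=0$. Assume that $d>p$. Let $u_0=s\circ h$, where $h$ is the homogeneous retraction of $\R^d$. This map is periodic, belongs to $W^{1,p}_{\mathrm{loc}}$, and is Lipschitz on the set of points at $\ell^\infty$ distance at most $1/8$ from the $p$-skeleton. We view it as a map on $\R^m$ that does not depend on the last $m-d$ variables. Applying (U) to $x\mapsto u_0(2Lx)$ and scaling back, we obtain smooth maps $v_k$ such that
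\[
v_k\to u_0\quad\text{in }L^p((-2L,2L)^m)\qquad\text{and}\qquad\int_{(-2L,2L)^m}|Dv_k|^p\le CL^m .
\]
Here and below, $C$ does not depend on $L$.

Let $K$ be the unit cubication of $[0,L]^d\times\{0\}$. By Fubini's theorem and Fatou's lemma, there are a point $a\in(0,1/8)^d\times(-L,L)^{m-d}$ and a subsequence such that $v_k\to u_0$ in $L^p(K^{p-1}+a)$ and
\[
\int_{K^p+a}|Dv_k|^p+\int_{K^{p-1}+a}|Dv_k|^p\le CL^d .
\]
On the $(p-1)$-faces, $W^{1,p}$ embeds compactly into $C^0$. Hence the convergence on $K^{p-1}+a$ is uniform. Fix a large $k$, and set $u=u_0(\cdot+a)$ and $v=v_k(\cdot+a)$.

Let $\Pi$ be the nearest point projection onto $\Nc$. Define a Lipschitz map $\Psi$ on the $p$-skeleton of $[0,1]\times K$ by
\[
\Psi=u\ \text{ on }\{0\}\times K^p,\qquad\Psi=v\ \text{ on }\{1\}\times K^p,\qquad\Psi=\Pi((1-t)u+tv)\ \text{ on }[0,1]\times K^{p-1}.
\]
Its energy is at most $CL^d$. This skeleton is simply connected, and $u_{\vert K^p}$ is homotopic to $s$ through the maps $u_0(\cdot+ta)$. So $\Psi$ has a lifting $\tilde\Psi$ for which $\tilde\Psi(0,\cdot)$ is homotopic to $\tilde s$ on $K^p$. Set
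\[
c(\sigma)=-\tilde\Psi_*\bigl[\partial([0,1]\times\sigma)\bigr].
\]
For a $p$-cycle $z$ of $K$, we have $c(z)=\kappa(z)-\tilde\Psi(1,\cdot)_*[z]$. The last term vanishes, because $v$, and hence its lifting, extends continuously to the contractible set $K$. Thus $c$ is a connection. Finally, the boundary of a cube is bi-Lipschitz to a sphere, whence $\sum_\sigma\bub(c(\sigma))\le C\int|D\Psi|^p\le CL^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
It suffices to complete $\tilde s$ into a periodic model. Take $G'=\Z^d$ and $\chi=\mathrm{id}$. Let $\phi$ be the equivariant chain map induced by a cellular map $\tN/G'\to\T^d$ that is the identity on fundamental groups. Let $\tilde s_\#$ be the chain map of an equivariant cellular approximation of $\tilde s$.

The chain modules of $\tN$ are free over $\Z G'$, and its reduced homology vanishes below degree $p$. Hence there are equivariant maps $D\colon C_j(\tN)\to C_{j+1}(\tN)$, for $j<p$, with $\mathrm{id}-\tilde s_\#\phi=\partial D+D\partial$ in these degrees. For $z\in C_p(\tN)$, the chain $z-\tilde s_\#\phi z-D\partial z$ is then a cycle. Its class $\rho(z)$ satisfies \eqref{eq:splitting}, and Proposition~\ref{prop:connecting} applies.
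\end{proof}

\section{Realization}\label{sect:realization}

We now construct targets from algebraic data. If a $\Z H$-module is given with a finite set of generators $f_j$, the \emph{word norm} $\|w\|$ is the least number of terms $\pm hf_j$, with $h\in H$, whose sum is $w$. This norm is $H$-invariant. Recall that $n=p+1$.

\begin{definition}\label{def:system}
A \emph{flux system} consists of a group $H$ with a finite classifying complex, a homomorphism $\partial\colon\Cc\to\Dc$ from a finitely generated $\Z H$-module to a finitely presented one, and an $H$-invariant homomorphism $\Phi\colon\Cc\to\Z$. The system is
\begin{enumerate}[label=(\roman*)]
\item \emph{flat} if there exist commuting elements $h_1,\dots,h_n\in H$, and $S\in\Cc$ and $T_1,\dots,T_n\in\Dc$, such that $\partial S=\sum_{i=1}^n(h_i-1)T_i$ and $\Phi(S)\ne0$;
\item \emph{subcritical} if $\sup\{|\Phi(S)|:\|\partial S\|\le R\}=o(R^{n/p})$ as $R\to\infty$.
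\end{enumerate}
\end{definition}

\begin{prop}\label{prop:realization}
For every flux system, there is a closed manifold $\Nc$ of dimension $2p+2$, with $\pi_1(\Nc)\simeq\Z^n\times H$ and $\tN$ $(p-1)$-connected, such that, for every $m>p$:
\begin{enumerate}[label=(\roman*)]
\item if the system is flat, then smooth maps are weakly dense in $W^{1,p}(Q^m;\Nc)$;
\item if the system is subcritical, then they are not.
\end{enumerate}
\end{prop}

Note that in (ii) we require no rate of decay. This will allow us to verify the hypothesis by compactness.

The group $\pi$ will be the finitely presented $\Z H$-module
\[
M=(\Dc\oplus\Z e)\big/\{\partial S-\Phi(S)e:S\in\Cc\},
\]
where $H$ fixes $e$. Its generators are those of $\Dc$, together with $e$. We regard $M$ as a module over $G=\Z^n\times H$, with trivial action of $\Z^n$. For $z\in Z_p(\R^n)$, let $V(z)$ be the sum of the coefficients of the unique $n$-chain with boundary $z$. The isoperimetric inequality gives $|V(z)|\le C|z|^{n/p}$.

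\begin{lemma}\label{lem:manifold}
There is a closed manifold $\Nc$ of dimension $2p+2$, with $\pi_1(\Nc)\simeq G$, with $\tN$ $(p-1)$-connected, and with $\pi\simeq M$, which has a periodic model of dimension $n$ such that $\kappa(z)=V(z)e$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item $\bub(\gamma)\le C\|\gamma\|$ for every $\gamma\in M$;
\item every $\gamma\in M$ can be written as $\gamma=a+be$, with $a\in M$, $b\in\Z$, and $\|a\|+|b|^{p/n}\le C\bub(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the product of $\T^n$ and of a finite classifying complex of $H$. Let $\pr\colon\widetilde Y\to\R^n$ be the projection. Let $X_0$ be the wedge of the $p$-skeleton of $Y$ and of one sphere $\Sp^p$ for each generator of $M$. Then $\widetilde X_0$ is $(p-1)$-connected, and
\[
\pi_p(X_0)=H_p(\widetilde X_0)=Z_p(\widetilde Y)\oplus F,
\]
where $F$ is the free $\Z G$-module on the generators of $M$. Let $\lambda\colon F\to M$ be the natural surjection, and let $\hat e\in F$ be the generator corresponding to $e$. The map
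\[
\theta(z,f)=V(\pr_\#z)\,e+\lambda(f)
\]
is a surjective homomorphism of $\Z G$-modules from $\pi_p(X_0)$ to $M$.

Since $\widetilde Y$ is contractible, $\ker\theta$ is generated by $\ker\lambda$ and by the elements $(\partial\tau,-V(\pr_\#\partial\tau)\hat e)$, where $\tau$ runs over representatives of the orbits of $(p+1)$-cells of $\widetilde Y$. Since $M$ is finitely presented over $\Z G$, the module $\ker\lambda$ is finitely generated. We attach $(p+1)$-cells to $X_0$ along finitely many generators of $\ker\theta$. The resulting finite complex $X$ has fundamental group $G$, its universal covering is $(p-1)$-connected, and $H_p(\widetilde X)\simeq M$.

Embed in $\R^{2p+3}$ a finite simplicial complex of dimension at most $p+1$ that is homotopy equivalent to $X$. Let $\Nc$ be the boundary of a smooth regular neighborhood of it \cite{Hi}. By general position, the natural map $\psi\colon\Nc\to X$ is $(p+1)$-connected. In particular, it induces isomorphisms on $\pi_j$ for $j\le p$. We take $\psi$ cellular, and denote by $(\psi_1,\psi_2)$ the induced map
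\[
C_p(\tN)\to C_p(\widetilde X)=C_p(\widetilde Y)\oplus F .
\]
Set $\phi=\pr_\#\psi_1$ and $\rho=\lambda\psi_2$, and let $\chi\colon G\to\Z^n$ be the projection. The inclusion of the $p$-skeleton of $\T^n$ in $X$ factors through $\psi$ up to homotopy, by a Lipschitz map $s$. Then $\kappa(z)=V(z)e$, and \eqref{eq:splitting} is the definition of $\theta$.

Assertion (a) holds because $\bub$ is subadditive and $G$-invariant. For (b), Lemma~\ref{lem:FF} provides a cycle $z$ of class $\gamma$ with $|z|\le C\bub(\gamma)$; the bound is attained because $|z|$ is an integer. We take $a=\rho(z)$ and $b=V(\phi z)$. By equivariance, $\|\rho(z)\|+|\phi z|\le C|z|$, and we conclude by the isoperimetric inequality.
\end{proof}

For this model, a connection is a cochain $c$ such that $c(\partial Q)=e$ for every unit cube $Q$.

\begin{proof}[Proof of Proposition~\ref{prop:realization}\,(i)]
Changing the signs of $S$ and of the $T_i$ if necessary, we have in $M$ a relation
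\[
qe=\sum_{i=1}^n(h_i-1)w_i,\qquad q=\Phi(S)\ge1 .
\]
For $x\in\Z^n$, let $Q_x=x+[0,1]^n$, and let $\sigma_{x,i}$ be the face of $Q_x$ that contains $x$ and is orthogonal to the $i$-th basis vector $\epsilon_i$. We orient these faces so that $\partial Q_x=\sum_i(\sigma_{x+\epsilon_i,i}-\sigma_{x,i})$. Write $x_1=qk+j$ with $0\le j<q$, and set $g_x=h_1^kh_2^{x_2}\cdots h_n^{x_n}$. Define
\[
c(\sigma_{x,1})=g_xw_1+je,\qquad
c(\sigma_{x,i})=\begin{cases}g_xw_i&\text{if }j=q-1,\\0&\text{if }j<q-1,\end{cases}\qquad\text{for }i\ge2 .
\]
If $j<q-1$, then $c(\partial Q_x)=e$. If $j=q-1$, then
\[
c(\partial Q_x)=g_x\sum_{i=1}^n(h_i-1)w_i-(q-1)e=e .
\]
So $c$ is a connection on every box, and its values have bounded word norm. By Lemma~\ref{lem:manifold}\,(a), $\Lambda(L)=O(L^n)$, and Proposition~\ref{prop:connecting}\,(i) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realization}\,(ii)]
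If $\|ke\|\le R$, then there are $T\in\Dc$, $j\in\Z$, and $S\in\Cc$ such that $\|T\|+|j|\le R$, $T=\partial S$, and $k=j+\Phi(S)$. Since the system is subcritical, it follows that
\begin{equation}\label{eq:distortion}
\lim_{|k|\to\infty}\frac{\|ke\|}{|k|^{p/n}}=+\infty .
\end{equation}
Assume that weak density holds for some $m\ge n$. By Proposition~\ref{prop:connecting}\,(ii) and Lemma~\ref{lem:manifold}\,(b), there is $A>0$ such that every $[0,L]^n$ has a connection $c=a+be$, with $a$ an $M$-valued cochain and $b$ an integer cochain, satisfying
\begin{equation}\label{eq:cost}
\sum_\sigma\bigl(\|a(\sigma)\|+|b(\sigma)|^{p/n}\bigr)\le AL^n .
\end{equation}

Let $\ell\le L/2$ be a power of $2$, and consider the cubes $Q\subset[0,L]^n$ with integer vertices and edge length $\ell$. There are at least $2^{-n}L^n$ of them, and each $p$-face lies on the boundary of at most $2\ell^p$ of them. Let $B=2^{n+2}A$. By \eqref{eq:cost}, at least $2^{-n-1}L^n$ of these cubes satisfy
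\begin{equation}\label{eq:good}
\sum_{\sigma\subset\partial Q}\bigl(\|a(\sigma)\|+|b(\sigma)|^{p/n}\bigr)\le B\ell^p .
\end{equation}
For such a cube, the identity $c(\partial Q)=\ell^ne$ gives
\[
\bigl\|(\ell^n-b(\partial Q))e\bigr\|=\|a(\partial Q)\|\le B\ell^p .
\]
By \eqref{eq:distortion}, this implies that $b(\partial Q)\ge\ell^n/2$ as soon as $\ell\ge\ell_0$, where $\ell_0$ does not depend on $L$. On the other hand, \eqref{eq:good} shows that $|b(\sigma)|^{1/n}\le B^{1/p}\ell$ for every $\sigma\subset\partial Q$. Summing over these cubes, we get
\[
2^{-n-3}L^n\le\frac1\ell\sum_{\sigma\,:\,|b(\sigma)|^{1/n}\le B^{1/p}\ell}|b(\sigma)| .
\]
We now sum over the powers of $2$ in $[\ell_0,L/2]$. Each face contributes a geometric series, whose sum is at most $2B^{1/p}|b(\sigma)|^{1-1/n}$. Since $1-1/n=p/n$, estimate \eqref{eq:cost} shows that the number of these powers of $2$ is at most $2^{n+4}AB^{1/p}$. This is false for $L$ large.
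\end{proof}

\section{Rational zeros}\label{sect:rational}

Theorem~\ref{thm:Q} follows from Proposition~\ref{prop:realization} and the next statement, since $n+n(r+1)=(p+1)(r+2)$.

\begin{prop}\label{prop:rational}
For every $P\in\Z[y_1,\dots,y_r]$, there is a flux system with $H=\Z^{n(r+1)}$ which is flat if $P$ has a rational zero, and subcritical otherwise.
\end{prop}

We first replace $P$ by a bilinear equation. Write $P=\sum_{|\alpha|\le\delta}P_\alpha y^\alpha$, with $\delta\ge1$. Let $U$ be the lattice of integer families $w=(w_\alpha)_{|\alpha|\le\delta}$, indexed by $\alpha\in\N^r$, and let
\begin{equation}\label{eq:W}
W=\Bigl\{w\in U:\sum_\alpha P_\alpha w_\alpha=0\Bigr\}.
\end{equation}
We denote by $w_0$ the component of index $\alpha=0$. For $\xi=(\xi_0,\dots,\xi_r)\in\R^{r+1}$, set
\[
\beta(\xi,w)=\bigl(\xi_0w_{\alpha+\epsilon_j}-\xi_jw_\alpha\bigr)_{|\alpha|<\delta,\ 1\le j\le r}.
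\]
Let $D=n(r+1)$, write the points of $\R^D$ as $x=(x^1,\dots,x^n)$ with $x^i\in\R^{r+1}$, and set
\[
B(x,w)=\bigl(\beta(x^1,w),\dots,\beta(x^n,w)\bigr).
\]
This bilinear map sends $\Z^D\times W$ into the lattice $W'$ of integer vectors of its target space.

\begin{lemma}\label{lem:bilinear}
If $B(x,w)=0$ for some $x\in\R^D\setminus\{0\}$ and some $w\in W$ with $w_0\ne0$, then $P$ has a rational zero.
\end{lemma}

\begin{proof}
Let $\xi=x^i$ be a nonzero block. The equations with $\alpha=0$ read $\xi_0w_{\epsilon_j}=\xi_jw_0$. They show that $\xi_0\ne0$, and that $y_j=\xi_j/\xi_0=w_{\epsilon_j}/w_0$ is rational. The other equations give $w_\alpha=w_0y^\alpha$, by induction on $|\alpha|$. Since $w\in W$, we get $P(y)=0$.
\end{proof}

We now define the system. The group $H=\Z^D$ acts on $\R^D$ by translations, and on $W\oplus W'$ by
\[
x\cdot(w,w')=(w,\,w'+B(x,w)).
\]
Let
\[
\Cc=C_n(\R^D)\otimes(W\oplus W')\qquad\text{and}\qquad\Dc=C_p(\R^D)\otimes(W\oplus W'),
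\]
with the diagonal action, and let $\partial$ be the cellular boundary. These modules are free of finite rank. A basis is given by the tensor products of the faces whose lowest vertex is $0$ with the basis vectors of $W$ and $W'$. If $x_\sigma$ denotes the lowest vertex of $\sigma$, the word norm is therefore
\begin{equation}\label{eq:norm}
\Bigl\|\sum_\sigma\sigma\otimes(w_\sigma,w'_\sigma)\Bigr\|=\sum_\sigma\bigl(|w_\sigma|+|w'_\sigma-B(x_\sigma,w_\sigma)|\bigr),
\end{equation}
with the $\ell^1$ norms of these bases on the right-hand side. Finally, consider the differential forms
\[
\zeta=x^1_0\,dx^2_0\wedge\dots\wedge dx^n_0\qquad\text{and}\qquad\omega=d\zeta=dx_0^1\wedge\dots\wedge dx_0^n,
\]
and set $\Phi(\sigma\otimes(w,w'))=w_0\int_\sigma\omega$. This homomorphism is integer-valued and $H$-invariant.

To study the system at large scales, we use integral currents, with mass denoted by $\Mass$. We need two theorems of Federer and Fleming \cite{FF}; see also \cite[Theorems~27.3 and~29.1]{Si}.
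\begin{itemize}
\item \emph{Compactness.} A sequence of integral $p$-cycles in $\R^D$ with bounded masses has a subsequence that converges weakly to an integer multiplicity rectifiable cycle of finite mass.
\item \emph{Deformation.} For $\varepsilon>0$, every compactly supported integral $p$-cycle $T$ can be written as $T=Z+\partial Y$, where $Z$ is an integer combination of $p$-faces of the grid of size $\varepsilon$, $Y$ has compact support, $\Mass(Z)\le C\Mass(T)$, and $\Mass(Y)\le C\varepsilon\Mass(T)$, with $C$ depending only on $D$.
\end{itemize}
We denote by $T+a$ the translate of a current $T$ by a vector $a$. If $T$ is a compactly supported cycle, then $T(\zeta)$ is invariant under translations. The following concentration-compactness lemma prevents our limits from vanishing.

\begin{lemma}\label{lem:nonvanishing}
Let $(T_k)$ be a sequence of compactly supported integral $p$-cycles in $\R^D$, with bounded masses, such that $|T_k(\zeta)|\ge c>0$. Then, along a subsequence, suitable translates of $T_k$ converge weakly to a nonzero current.
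\end{lemma}

\begin{proof}
Apply the deformation theorem with a fixed $\varepsilon$, so small that $T_k=Z_k+\partial Y_k$ with $\Mass(Y_k)\le c/4$. Then $|Z_k(\zeta)|\ge3c/4$. The number of faces of $Z_k$, counted with multiplicity, is bounded. After extraction, we may therefore group these faces into clusters, and write
\[
Z_k=\sum_{i=1}^I(Z^i+a_k^i),\qquad|a_k^i-a_k^j|\to\infty\quad\text{for }i\ne j,
\]
where the polyhedral chains $Z^i$ do not depend on $k$. Each $Z^i$ is a cycle, because $Z_k$ is one. After a further extraction, $T_k-a_k^i\to T^i$ and $Y_k-a_k^i\to Y^i$ weakly, for each $i$. We have $T^i=Z^i+\partial Y^i$. Since the clusters drift apart, we also have $\sum_i\Mass(Y^i)\le c/4$.

Assume that $T^i=0$. Let $\vartheta$ be a smooth compactly supported function equal to $1$ near $0$. For $t$ large,
\[
Z^i(\zeta)=-Y^i\bigl(d(\vartheta(\cdot/t)\zeta)\bigr).
\]
The forms on the right-hand side are uniformly bounded and converge pointwise to $\omega$ as $t\to\infty$. Hence $|Z^i(\zeta)|\le\Mass(Y^i)$. If all the $T^i$ vanished, we would obtain $3c/4\le c/4$.
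\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rational}]
\emph{Step 1: A rational zero makes the system flat.} Let $P(y)=0$, and let $t\ge1$ be a common denominator of the coordinates of $y$. Set $\xi=t(1,y)\in\Z^{r+1}$ and $w=t^\delta(y^\alpha)_\alpha\in W$. Then $\beta(\xi,w)=0$. Let $h_i\in\Z^D$ be the vector whose $i$-th block is $\xi$ and whose other blocks vanish. Each $h_i$ fixes $(w,0)$.

Let $\gamma$ be a lattice path from $0$ to $\xi$ in $\R^{r+1}$, and set $S=(\gamma\times\dots\times\gamma)\otimes(w,0)$, with $n$ factors. We have $\partial S=\sum_i(h_i-1)T_i$, where $(-1)^{i-1}T_i$ is obtained from $S$ by replacing the $i$-th factor with the point $0$. Moreover, $\Phi(S)=t^{\delta+n}\ne0$.

\emph{Step 2: Rescaling.} Assume now that the system is not subcritical. We shall find a rational zero. There are $c>0$, $R_k\to\infty$, and $S_k\in\Cc$ such that
\[
\|\partial S_k\|\le R_k\qquad\text{and}\qquad|\Phi(S_k)|\ge cR_k^{n/p}.
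\]
The two components of $\partial S_k$ are cycles $A_k$ and $A'_k$, with coefficients in $W$ and $W'$ respectively. We regard them as vector-valued currents. If $T$ is a current with coefficients in $W\otimes\R$, we denote by $B(x,T)$ the current obtained by applying $B(x,\cdot)$ to its coefficient at each point $x$. By \eqref{eq:norm},
\[
\Mass(A_k)+\Mass\bigl(B(x,A_k)-A'_k\bigr)\le CR_k .
\]
Let $T_k$ be the image of $A_k$ under the dilation $x\mapsto R_k^{-1/p}x$, and let $T_k^0$ be the integral cycle obtained by taking the component $w_0$ of its coefficients. Then $\Mass(T_k)\le C$, and Stokes' theorem gives $|T_k^0(\zeta)|\ge c$. Since $B$ is linear in $x$, we also have
\begin{equation}\label{eq:almost}
B(x,T_k)\text{ differs from a cycle by a current of mass at most }CR_k^{-1/p}.
\end{equation}
These properties are preserved when $T_k$ is translated, because $B(a,T_k)$ is a cycle for every constant vector $a$.

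By Lemma~\ref{lem:nonvanishing}, we may assume that $T_k^0$ has a nonzero weak limit. We apply the compactness theorem to the coordinates of $T_k$ in a basis $(w^\mu)$ of $W$. Along a subsequence, $T_k\to T=\sum_\mu T^\mu w^\mu$, where each $T^\mu$ is an integer multiplicity rectifiable cycle. Thus $T$ is carried by a $p$-rectifiable set $\Sigma$, with a measurable orientation $\vec\tau$ and a multiplicity
\[
\theta\colon\Sigma\to W,
\]
and $\theta_0\ne0$ on a subset of positive $\mathcal H^p$ measure. By \eqref{eq:almost}, the current $B(x,T)$ is a cycle.

\emph{Step 3: The tangent planes.} Let $B_l$ be a scalar component of $B$, and consider the linear functions $b_\mu=B_l(\cdot,w^\mu)$. For every smooth compactly supported $(p-1)$-form $\psi$, since $B(x,T)$ and the $T^\mu$ are cycles,
\[
0=\sum_\mu T^\mu(b_\mu\,d\psi)=-\sum_\mu T^\mu(db_\mu\wedge\psi)=-\int_\Sigma\bigl\langle\vec\tau,\,B_l(\cdot,\theta)\wedge\psi\bigr\rangle\,d\mathcal H^p .
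\]
Hence, at $\mathcal H^p$-almost every $x\in\Sigma$, each of the linear forms $B_l(\cdot,\theta(x))$ vanishes on the approximate tangent plane of $\Sigma$. We choose such a point with $\theta_0(x)\ne0$, and apply Lemma~\ref{lem:bilinear} to $\theta(x)$ and to a nonzero tangent vector.
\end{proof}

\section{Integer zeros}\label{sect:integer}

Theorem~\ref{thm:Z} follows from Proposition~\ref{prop:realization} and the next statement.

\begin{prop}\label{prop:integer}
For every $P\in\Z[y_1,\dots,y_r]$, there is a flux system with $H=F_2\times\Z^p$ which is flat if $P$ has an integer zero, and subcritical otherwise.
\end{prop}

We replace one direction of the Euclidean space by a forest with two kinds of edges. A flow in this forest can pass from one kind to the other without branching only by exhibiting a zero of $P$. In a forest, every branching has to be paid for by a leaf.

Choose $t_1,\dots,t_r,a,b\in F_2$ that freely generate a subgroup. Let $A=\langle t_1,\dots,t_r\rangle$, and let $t\mapsto\bar t\in\Z^r$ be the abelianization of $A$. We view the lattice $U$ of Section~\ref{sect:rational} as the dual of the group of integer polynomials of degree at most $\delta$, and let $A$ act on $U$ by
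\[
(tw)(f)=w\bigl(f(\cdot+\bar t)\bigr).
\]
The component $w_0=w(1)$ is invariant. The evaluation maps $\nu(y)=(y^\alpha)_\alpha$, for $y\in\Z^r$, satisfy $t\nu(y)=\nu(y+\bar t)$. We set $U_a=\Z\nu(0)$ and $U_b=W$, with $W$ as in \eqref{eq:W}. Note that $\nu(y)\in U_b$ if and only if $P(y)=0$.

Consider the graph whose vertices are the pairs $(\gamma A,\pm)$, for $\gamma\in F_2$, and which has an edge $(\gamma,c)$ from $(\gamma A,-)$ to $(\gamma cA,+)$ for every $\gamma\in F_2$ and every $c\in\{a,b\}$. This graph is a forest. Indeed, a closed path without backtracking would give an element
\[
c_1u_1c_2^{-1}u_2c_3\cdots u_{2k-1}c_{2k}^{-1}\in A,
\]
where $c_j\in\{a,b\}$, $u_j\in A$, and $u_j\ne1$ whenever $c_j=c_{j+1}$. This is impossible in the free product $A*\langle a\rangle*\langle b\rangle$.

Define the $\Z F_2$-modules
\[
E_0=(\Z F_2\otimes_{\Z A}U)_-\oplus(\Z F_2\otimes_{\Z A}U)_+\qquad\text{and}\qquad E_1=(\Z F_2\otimes_\Z U_a)\oplus(\Z F_2\otimes_\Z U_b).
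\]
The module $E_0$ is finitely presented, and $E_1$ is free of finite rank. As abelian groups, $E_0$ has one copy of $U$ at each vertex, and $E_1$ has one copy of $U_c$ on each edge $(\gamma,c)$. Define $\partial_1\colon E_1\to E_0$ and $\varphi\colon E_1\to\Z$ by
\[
\partial_1(\gamma\otimes w)_c=(\gamma c\otimes w)_+-(\gamma\otimes w)_-,\qquad\varphi((\gamma\otimes w)_a)=0,\qquad\varphi((\gamma\otimes w)_b)=w_0 .
\]
For a vertex $v$ of sign $-$, let $\varphi_v(f)$ be the contribution to $\varphi(f)$ of the edges issuing from $v$, so that $\varphi=\sum_v\varphi_v$. As generators of $E_0$ and $E_1$ we take the elements $1\otimes w$, with $w$ in fixed bases of $U$, $U_a$, and $U_b$. Each translate of a generator is carried by one vertex or one edge, and has a bounded component $w_0$.

\begin{lemma}\label{lem:branching}
Assume that $P$ has no integer zero. For every $f\in E_1$, we have $|\varphi_v(f)|\le C\|\partial_1f\|$ for every $v$, and $\varphi_v(f)\ne0$ for at most $2\|\partial_1f\|$ vertices $v$.
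\end{lemma}

\begin{proof}
The components $w_0$ of the coefficients of $f$ form an integer $1$-chain in the forest, whose boundary has $\ell^1$ norm at most $C\|\partial_1f\|$. Up to sign, the coefficient of this chain on an edge at $v$ is the sum of the coefficients of its boundary in the branch that lies beyond this edge. These branches are disjoint, and the first estimate follows.

The element $\partial_1f$ is nonzero at no more than $\|\partial_1f\|$ vertices. These include all the leaves of the finite forest on which $f$ is supported. In a finite forest, the vertices of degree at least three are no more numerous than the leaves. It thus suffices to prove that $\varphi_v(f)=0$ if $v=(\gamma A,-)$ has degree two in the support of $f$ and $\partial_1f$ vanishes at $v$.

Let $(\gamma u,c)$ and $(\gamma u',c')$ be the two edges at $v$, with $u,u'\in A$, and let $w$ and $w'$ be their nonzero coefficients. Then $uw+u'w'=0$. If $c=c'$, we have $w_0+w'_0=0$, and so $\varphi_v(f)=0$. If $c=a$ and $c'=b$, then $w=k\nu(0)$ with $k\ne0$, and $w'=-k\nu(\bar u-\bar u')$ belongs to $U_b$. This gives $P(\bar u-\bar u')=0$, which is excluded.
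\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:integer}]
Let $\Cc$ and $\Dc$ be the modules of finitely supported maps from $\Z^p$ to $E_1$ and to $E_0\oplus E_1^p$ respectively. The generators $s_1,\dots,s_p$ of $\Z^p$ act on them by translations. Set
\[
\partial S=\bigl(\partial_1S,\,(s_1-1)S,\dots,(s_p-1)S\bigr)\qquad\text{and}\qquad\Phi(S)=\sum_{x\in\Z^p}\varphi(S(x)).
\]

\emph{Step 1: An integer zero makes the system flat.} Let $P(y)=0$, choose $t\in A$ with $\bar t=y$, and set
\[
g=t^{-1}bta^{-1}\qquad\text{and}\qquad f=(t^{-1}\otimes\nu(y))_b-(g\otimes\nu(0))_a .
\]
Since $\nu(y)=t\nu(0)$, we have $\partial_1f=(g-1)(1\otimes\nu(0))_-$. Moreover, $\varphi(f)=1$. Let $S\in\Cc$ be equal to $f$ at the origin and to $0$ elsewhere. Then $S$ satisfies the definition of flatness, with the $n$ commuting elements $g,s_1,\dots,s_p$.

\emph{Step 2: Otherwise, the system is subcritical.} Assume that $P$ has no integer zero, and let $\|\partial S\|\le R$. For each vertex $v$ of sign $-$, consider the function $F_v=\varphi_v\circ S\colon\Z^p\to\Z$. Let $\alpha_v$ be the cardinality of its support, and let $\beta_v=\sum_i\|(s_i-1)F_v\|_{\ell^1}$. By Lemma~\ref{lem:branching} and the definition of $\partial$,
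\[
\|F_v\|_{\ell^1}\le CR,\qquad\sum_v\alpha_v\le2R,\qquad\sum_v\beta_v\le CR .
\]
H\"older's inequality and the Sobolev inequality on $\Z^p$ also give
\[
\|F_v\|_{\ell^1}\le\alpha_v^{1/p}\|F_v\|_{\ell^{p/(p-1)}}\le C\alpha_v^{1/p}\beta_v .
\]
We take the geometric mean of the two bounds for $\|F_v\|_{\ell^1}$, with weights $1/n$ and $p/n$, and sum over $v$. By H\"older's inequality,
\[
|\Phi(S)|\le CR^{1/n}\sum_v\alpha_v^{1/n}\beta_v^{p/n}\le CR^{1+1/n}.
\]
Since $1+1/n<1+1/p=n/p$, the system is subcritical.
\end{proof}

\section{Undecidability}\label{sect:undecidability}

We use the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{Mat}. It states that every recursively enumerable subset of $\N$ is of the form
\[
\{k\in\N: P(k,\cdot)\text{ has a zero in }\Z^r\}
\]
for some $r$ and some integer polynomial $P$. In particular, no algorithm decides whether a polynomial has an integer zero.

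\begin{proof}[Proof of Corollary~\ref{cor:undecidable}]
By Theorem~\ref{thm:Z}, it suffices to compute a triangulation of $\Nc'_P$ from $P$. A basis of $W$ is obtained by linear algebra over $\Z$. The presentation of $M$, and the generators of $\ker\theta$ in the proof of Lemma~\ref{lem:manifold}, are then explicit.

Since the word problem is solvable in $G$, one can compute the class in $H_p(\widetilde X_0)$ of a given based simplicial map from a subdivided sphere to $X_0$. An exhaustive search therefore produces simplicial attaching maps, and hence a simplicial complex of dimension at most $p+1$ that is homotopy equivalent to $X$. We embed it linearly in $\R^{2p+3}$, with rational vertices in general position, and extend a subdivision of it to a triangulation of a large cube. The boundary of its neighborhood in the second barycentric subdivision is a smooth triangulation of the boundary of a smooth regular neighborhood \cite{Hi}.
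\end{proof}

The same argument computes a triangulation of $\Nc_P$. According to the preprint \cite{BB}, the set $\Z$ is Diophantine over $\Q$, that is, it is a projection of the set of rational zeros of a system of integer polynomials. Granting this result, take a recursively enumerable set that is not recursive, and combine the equations by a sum of squares. We obtain a computable sequence of polynomials, in a fixed number $r$ of variables, for which the existence of a rational zero is undecidable. By Theorem~\ref{thm:Q}, weak density is then undecidable among the targets with fundamental group $\Z^{(p+1)(r+2)}$.

We close with the comparison announced in the introduction. If $\pi_1(\Nc)\simeq\Z^d$ and $\tN$ is $(p-1)$-connected, then $\pi_p(\Nc)=H_p(\tN)$ is the homology of a complex of free modules over $\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$, which can be read from a triangulation. Gr\"obner bases compute a presentation of this module and decide whether it vanishes. By Bethuel's theorem, strong density in $W^{1,p}(Q^m;\Nc)$ is thus decidable for these targets, whereas deciding weak density is at least as hard as deciding the existence of rational points.

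\begin{thebibliography}{99}

\bibitem{ABL} F. Almgren, W. Browder, and E. H. Lieb, \emph{Co-area, liquid crystals, and minimal surfaces}, Partial differential equations (Tianjin, 1986), Lecture Notes in Math. 1306, Springer, 1988.

\bibitem{An} D. J. Anick, \emph{Diophantine equations, Hilbert series, and undecidable spaces}, Ann. of Math. 122 (1985).

\bibitem{Be90} F. Bethuel, \emph{A characterization of maps in $H^1(B^3,S^2)$ which can be approximated by smooth maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{Be91} F. Bethuel, \emph{The approximation problem for Sobolev maps between two manifolds}, Acta Math. 167 (1991).

\bibitem{Be20} F. Bethuel, \emph{A counterexample to the weak density of smooth maps between manifolds in Sobolev spaces}, Invent. Math. 219 (2020).

\bibitem{BBC} F. Bethuel, H. Brezis, and J.-M. Coron, \emph{Relaxed energies for harmonic maps}, Variational methods (Paris, 1988), Birkh\"auser, 1990.

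\bibitem{BB} M. Bhargava and A. Burungale, \emph{A Diophantine definition of $\Z$ in $\Q$}, preprint, arXiv:2611.16130.

\bibitem{BPVS} P. Bousquet, A. C. Ponce, and J. Van Schaftingen, \emph{Strong density for higher order Sobolev spaces into compact manifolds}, J. Eur. Math. Soc. 17 (2015).

\bibitem{BM} H. Brezis and P. Mironescu, \emph{Density in $W^{s,p}(\Omega;N)$}, J. Funct. Anal. 269 (2015).

\bibitem{CO} G. Canevari and G. Orlandi, \emph{Topological point singularities of manifold-valued maps and approximability by smooth maps}, preprint, arXiv:2605.28622.

\bibitem{D} A. Detaille, \emph{A complete answer to the strong density problem in Sobolev spaces with values into compact manifolds}, arXiv:2305.12589.

\bibitem{DVS} A. Detaille and J. Van Schaftingen, \emph{Analytical obstructions to the weak approximation of Sobolev mappings into manifolds}, arXiv:2412.12889.

\bibitem{Dong} R. Dong, \emph{Linear equations with monomial constraints and decision problems in abelian-by-cyclic groups}, Proc. ACM--SIAM Symposium on Discrete Algorithms, 2025.

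\bibitem{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).

\bibitem{Haj} P. Haj\l asz, \emph{Approximation of Sobolev mappings}, Nonlinear Anal. 22 (1994).

\bibitem{HL2} F. Hang and F. Lin, \emph{Topology of Sobolev mappings II}, Acta Math. 191 (2003).

\bibitem{HL3} F. Hang and F. Lin, \emph{Topology of Sobolev mappings III}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{Hi} M. W. Hirsch, \emph{Smooth regular neighborhoods}, Ann. of Math. 76 (1962).

\bibitem{Man} F. Manin, \emph{Volume distortion in homotopy groups}, Geom. Funct. Anal. 26 (2016).

\bibitem{Mat} Yu. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{MVS} A. Monteil and J. Van Schaftingen, \emph{Uniform boundedness principles for Sobolev maps into manifolds}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).

\bibitem{OAI} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint, 2026.

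\bibitem{PR} M. R. Pakzad and T. Rivi\`ere, \emph{Weak density of smooth maps for the Dirichlet energy between manifolds}, Geom. Funct. Anal. 13 (2003).

\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. 3, Australian National University, 1983.

\bibitem{Wh} B. White, \emph{Infima of energy functionals in homotopy classes of mappings}, J. Differential Geom. 23 (1986).

\end{thebibliography}

\end{document}
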